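\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{setup}[theo]{Setting}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\e}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}

\begin{document}

\title[Almost non-negative Ricci curvature]{Compact K\"ahler three-folds with almost non-negative Ricci curvature}
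\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a gap theorem. There is a universal constant $\e>0$ such that a compact K\"ahler three-fold carrying a K\"ahler metric with $\Ric\cdot\diam^2\ge-\e$ is rationally connected or has nef anti-canonical bundle. No bound is assumed on the volume, the sectional curvature, the K\"ahler class or the topology. It follows that every such three-fold has a locally constant MRC fibration over a Calabi--Yau manifold. In particular, its Albanese map is a holomorphic fiber bundle and its fundamental group is virtually abelian. The Riemannian analogues of these last two statements are false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and the main results}

A compact K\"ahler manifold with nef anti-canonical bundle is a locally constant fibration, with rationally connected fiber, over a manifold with $c_1=0$. This was proved by Cao and Cao--H\"oring for projective manifolds \cite{Cao19,CH19}, by Matsumura--Wu for K\"ahler three-folds \cite{MW}, and by Matsumura--Wang--Wu--Zhang in general \cite{MWWZ}.

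Nefness is a limiting condition. It says that a fixed K\"ahler class contains a metric with $\Ric\ge-\e$ for \emph{every} $\e>0$ \cite{DPS93}. Riemannian geometry suggests a different hypothesis: the existence of a \emph{single} metric with
\begin{equation}\label{eq-main}
\diam(X,\omega)^2\cdot\Ric(\omega)\ \ge\ -\e\,\omega ,
\end{equation}
where $\e$ depends only on the dimension. We propose that the structure theorem is stable in this sense.

\begin{conj}\label{conj}
For each $n$ there is $\e>0$ with the following property. If a compact K\"ahler $n$-fold $X$ has a K\"ahler metric satisfying \eqref{eq-main}, then there is a locally constant fibration $X\to Y$ whose fiber is rationally connected and whose base is a compact K\"ahler manifold with $c_1(Y)=0$.
\end{conj}

Nothing comparable holds for Riemannian metrics. Under \eqref{eq-main} the fundamental group is virtually nilpotent \cite{KW}, but nilmanifolds show that it need not be virtually abelian. The manifold fibers over a torus of dimension $b_1$ if $b_1$ is maximal \cite{Col97}, or under extra assumptions on sectional curvature or local regularity \cite{Yam88,Yam91,HHWZ}. Anderson's examples show that it need not do so in general \cite{And92}. The rigidity theorems of Kapovitch--Lott for almost Ricci-flat four-manifolds assume a lower volume bound \cite{KL}. Our results need no assumption of this kind.

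\begin{theo}\label{thm-main}
Conjecture \ref{conj} holds for $n\le3$.
\end{theo}

This follows from a gap theorem.

\begin{theo}\label{thm-gap}
There is a universal $\e>0$ with the following property. Let $X$ be a compact K\"ahler manifold with a K\"ahler metric satisfying \eqref{eq-main}. Assume that $\dim X\le2$, or that $\dim X=3$ and $X$ is not rationally connected. Then $-K_X$ is nef.
\end{theo}

\begin{cor}\label{cor}
Let $X$ be a compact K\"ahler three-fold satisfying \eqref{eq-main} with this $\e$.
\begin{enumerate}
\item The Albanese map of $X$ is a holomorphic fiber bundle, and $\pi_1(X)$ is virtually abelian.
\item If $X$ is not projective, then a finite \'etale cover of $X$ has $c_1=0$, or is the product of $\PP^1$ and a K3 surface, or is the projectivization of a numerically flat bundle of rank two over a two-dimensional torus.
\end{enumerate}
\end{cor}

Theorem \ref{thm-gap} is deduced from a cohomological statement.

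\begin{defi}
The class $-K_X$ is \emph{$\e$-nef} if there is a K\"ahler class $\alpha$ such that $\alpha-K_X$ is K\"ahler and every closed positive current in $\alpha$ has all its Lelong numbers at most $\e$.
\end{defi}

If $-K_X$ is nef, then it is $\e$-nef for every $\e>0$: take for $\alpha$ a small multiple of any K\"ahler class.

\begin{theo}\label{thm-coh}
There is a universal $\e>0$ such that, on a compact K\"ahler three-fold which is not rationally connected, $-K_X$ is nef whenever it is $\e$-nef.
\end{theo}

Two questions are left open. We do not prove Conjecture \ref{conj} for $n\ge4$. For rationally connected three-folds its conclusion is trivial, and we do not decide whether \eqref{eq-main} forces $-K_X$ to be nef in that case.

\subsection{Strategy of the proof}

The metric is used only once. A continuity argument for a Monge--Amp\`ere equation shows, in every dimension, that \eqref{eq-main} makes $-K_X$ $C\e$-nef (Corollary \ref{cor-lelong}).

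The rest of the proof rests on integrality. The class $\alpha$ cannot dominate a divisor with a coefficient of definite size. So we show that each failure of the expected structure produces such a divisor, or a non-zero integer of absolute value less than one. The manifolds are not known in advance to form a bounded family, and all the bounds must be universal.

Let $R(X)$ be the base of the MRC fibration. The case $\dim R(X)=3$ follows from uniform non-vanishing of plurigenera.

When $\dim R(X)=2$, we push forward the square of a K\"ahler class. This idea comes from \cite{MW}, where the square of $-K$ is pushed forward along a $\QQ$-conic bundle. Our formula (Proposition \ref{prop-formula}) holds on $X$ itself. It excludes the first birational step of the Minimal Model Program, so neither flips nor orbifold bundles appear.

When $\dim R(X)=1$, we run the Minimal Model Program with scaling and show that its outcome is locally constant up to a small modification. This uses positivity of direct images in the manner of \cite{Cao19,CH19}, together with the fact that an almost nef bundle of bounded rank on a curve is nef. Multiplier ideals then show that $X$ is recovered by blowing up constant multi-sections.

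\subsection*{Notation and Conventions}

We identify divisors with their classes, and write $\gamma\ge\gamma'$ if $\gamma-\gamma'$ is pseudo-effective. Lelong numbers are normalized to agree with multiplicities of divisors. The pull-back of a class by a meromorphic map is obtained by pulling back to a resolution and pushing forward. In Sections \ref{sec3} and \ref{sec4}, the letter $C$ denotes a universal constant when it is used as a number, and $\e$ is a positive rational number smaller than finitely many universal constants.

\section{Preliminary Results}

\subsection{Lelong numbers under a lower Ricci bound}

The following is a lower bound for Tian's $\alpha$-invariant \cite{Tia87}. The equation in the proof is of the type used in \cite{DPS93}.

\begin{prop}\label{prop-skoda}
For each $n$ there is $\delta>0$ with the following property. If $(X,\omega)$ is a compact K\"ahler $n$-fold with $\Ric(\omega)\ge-\omega$ and $\diam(X,\omega)\le\delta$, then $e^{-\varphi}$ is integrable for every $\omega$-psh function $\varphi$.
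\end{prop}

\begin{proof}
In this proof, constants depend only on $n$. We use three facts about a K\"ahler metric with $\Ric\ge-2$, diameter $D\le1$ and normalized volume measure $\nu$.
\begin{itemize}
\item[(a)] If $\Delta\psi\ge-2n$, then $\sup\psi-\int\psi\,d\nu\le CD^2$. This is the lower bound for the Green function \cite[Theorem 3.2]{BM87}.
\item[(b)] The Poincar\'e inequality holds with constant $CD^2$ \cite{LY80}.
\item[(c)] Every ball of radius $D/4$ has measure at least $1/C$, by Bishop--Gromov.
\end{itemize}

By decreasing regularization \cite{BK07}, it suffices to bound $\int e^{-\varphi}$ uniformly for smooth $\omega$-psh functions with $\sup\varphi=0$. By the Aubin--Yau theorem, there is a smooth family of K\"ahler metrics $\omega_s=\omega+\ddb u_s$, $s\in[0,1]$, with
\[
\omega_s^n=e^{h_s}\omega^n,\qquad h_s=2u_s-s\varphi,\qquad \omega_0=\omega .
\]
They satisfy
\[
\Ric(\omega_s)=\Ric(\omega)+2\omega-2\omega_s+s\,\ddb\varphi\ge-2\omega_s .
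\]
Let $\mu_s$ and $D_s$ be the normalized volume measure and the diameter of $\omega_s$.

Suppose that $D_s\le1$. Both $-u_s$ and $\varphi-u_s$ are $\omega_s$-psh. Hence
\[
-h_s=(2-s)(-u_s)+s(\varphi-u_s)
\]
is $2\omega_s$-psh. Jensen's inequality gives $\int h_s\,d\mu_s\ge0$, so (a) yields
\begin{equation}\label{eq-density}
h_s\ge-CD_s^2 .
\end{equation}
Since both measures have mass one, $|\mu_s(A)-\mu_0(A)|\le CD_s^2$ for every Borel set $A$.

Take two points at $\omega_s$-distance $D_s$, and let $\rho$ be the $\omega_s$-distance from one of them. By (c), there is $D_*\in(0,1)$ such that, if $D_s\le D_*$, the $\omega_s$-balls of radius $D_s/4$ about these points have $\mu_0$-measure at least $1/C$. Applying (b) to $\omega$, we get
\[
\frac{D_s^2}{C}\le\operatorname{Var}_{\mu_0}(\rho)\le C\delta^2\int\operatorname{tr}_\omega\omega_s\,d\mu_0=Cn\delta^2 .
\]
Thus $D_s\le D_*$ implies $D_s\le C\delta$. For small $\delta$, continuity in $s$ gives $D_s\le C\delta$ for all $s\in[0,1]$.

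Decrease $\delta$ further. By (a) for $\omega$, the set $\{\varphi\ge-1\}$ has $\mu_0$-measure at least $3/4$, hence $\mu_1$-measure at least $1/2$. On this set $u_1\ge-1$, by \eqref{eq-density}. By (a) for $\omega_1$, we have $\int(u_1-\inf u_1)\,d\mu_1\le1/2$. Therefore $\inf u_1\ge-2$, and
\[
\int e^{-\varphi}\,d\mu_0=\int e^{-2u_1}\,d\mu_1\le e^4. \qedhere
\]
\end{proof}

\begin{cor}\label{cor-lelong}
If $(X,\omega)$ satisfies \eqref{eq-main} with $\e\le\delta^2$, then $-K_X$ is $(2n\e/\delta^2)$-nef.
\end{cor}

\begin{proof}
Rescale so that the diameter is $\delta$. Then $\Ric(\omega)\ge-\kappa\omega$, with $\kappa=\e/\delta^2\le1$. By Proposition \ref{prop-skoda}, closed positive currents in $\{\omega\}/2\pi$ have Lelong numbers at most $n$. Take $\alpha=2\kappa\{\omega\}/2\pi$.
\end{proof}

\subsection{Classes with small Lelong numbers}

\begin{lemm}\label{lem-small}
Let $\gamma$ be a $(1,1)$-class on a compact K\"ahler manifold $X$. Assume that all closed positive currents in $\gamma$ have Lelong numbers at most $\e$ on a dense Zariski open set $U$.
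\begin{enumerate}
\item If $U=X$ and $\gamma\ge aD$ for a non-zero effective integral divisor $D$, then $a\le\e$.
\item Let $f\colon X\dashrightarrow S$ be a dominant map to a smooth K\"ahler surface, and let $M$ be a nef class on $S$. If $\gamma\ge f^*M$, then $M^2\le\e^2$.
\end{enumerate}
\end{lemm}

\begin{proof}
The first statement is immediate. For the second, choose $x\in U$ at which $f$ is a holomorphic submersion. Blow up $f(x)$, with exceptional curve $E$. If $0<r^2<M^2$, the class $M-rE$ lies in the positive cone, and so it is big. Hence $M$ contains a positive current with Lelong number at least $r$ at $f(x)$. Pulling it back gives $r\le\e$.
\end{proof}

\subsection{Direct images over curves}

We use the following form of the positivity theorems \cite[Theorem 5.1.2]{PT18} and \cite[Theorem 21.1]{HPS18}.

\begin{theo}\label{thm-pos}
Let $f\colon V\to E$ be a fibration from a projective manifold onto a curve, with general fiber $F$. Let $L$ be a divisor, $\Delta$ an effective $\QQ$-divisor, $k$ a positive integer, and $\lambda\in\QQ$. Assume that
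\[
L+\lambda F\equiv k(K_{V/E}+\Delta).
\]
\begin{enumerate}
\item If $(F,\Delta|_F)$ is klt, every quotient bundle of $f_*\cO(L)$ has slope at least $-\lambda$.
\item If $k=1$, the same bound holds for $f_*(\cJ(\Delta)\otimes\cO(L))$, with no assumption on singularities.
\end{enumerate}
In particular, $K_{V/E}+\Delta$ is pseudo-effective whenever $(F,\Delta|_F)$ is klt and $K_F+\Delta|_F$ is $\QQ$-effective.
\end{theo}

Statement (1) and the last assertion remain true when $V$ is normal and $\QQ$-factorial with isolated singularities, and $L$ is a Weil divisor. Indeed, resolve the singular points and add a large exceptional divisor, which is vertical.

Now let $E$ be an elliptic curve. A locally constant fibration over $E$ has the form $(\CC\times F)/\pi_1(E)$, where $\pi_1(E)$ acts on $F$ by automorphisms. We call a line bundle \emph{invariant} if it comes from a $\pi_1(E)$-linearized line bundle on $F$, and we extend the term to $\QQ$-linear combinations. The canonical bundle is invariant. Recall that a vector bundle on a curve is numerically flat if it is nef of degree zero.

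\begin{lemm}\label{lem-flat}
Let $E$ be an elliptic curve.
\begin{enumerate}
\item Let $\bigoplus\cV_p$ be a graded $\cO_E$-algebra with all $\cV_p$ numerically flat. Assume that its general fiber is the section ring of a very ample line bundle and is generated in degree one. Then $\operatorname{Proj}\bigoplus\cV_p\to E$ is locally constant, and $\cO(1)$ is invariant. Moreover, every nef subsheaf of $\cV_p$ becomes a constant subspace over the universal cover of $E$.
\item On a locally constant fibration over $E$ with an invariant relatively ample line bundle, an invariant class which is nef on the fiber is nef.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Numerically flat bundles carry canonical flat connections. These are compatible with tensor products, and all holomorphic maps between the bundles are parallel \cite[Section 3]{Sim92}. This applies to the multiplication maps, as in \cite{Cao19}. A nef subsheaf of $\cV_p$ has degree zero, so it is numerically flat and its inclusion is parallel.

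(2) By passing to a limit, it suffices to treat an invariant line bundle which is very ample on the fiber. Its direct image comes from a representation of the abelian group $\pi_1(E)$. It is therefore an iterated extension of line bundles of degree zero, and hence nef.
\end{proof}

\section{Fibrations by Rational Curves and the Minimal Model Program}\label{sec3}

\subsection{A formula for the adjoint class}\label{sub-formula}

Let $X$ be a compact K\"ahler three-fold. Let $f\colon X\dashrightarrow S$ be an almost holomorphic fibration onto a smooth K\"ahler surface, with general fiber $R\cong\PP^1$. By flattening, we choose $S$ so that no divisor of $X$ is mapped to a point. Let $\pi\colon W\to X$ and $g\colon W\to S$ resolve $f$, with $\pi$ an isomorphism wherever $f$ is holomorphic.

Let $\cF$ be the foliation defined by $f$. For a vertical prime divisor $D\subset X$, let $m_D$ be the multiplicity of $f$ along $D$. Then
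\begin{equation}\label{eq-KF}
K_X-K_\cF=f^*K_S+\sum(m_D-1)D .
\end{equation}

For a nef and big class $b$ on $X$ with $b\cdot R=2$, put
\[
M(b)=g_*\big((\pi^*b)^2\big).
\]
This class is pseudo-effective and non-negative on curves, hence nef. It is non-zero, and $M(b)^2=(\pi^*b)^2\cdot g^*M(b)>0$. The Khovanskii--Teissier inequality for $\pi^*b$ and $g^*M(b)$ reads $(M(b)^2)^2\ge b^3\cdot2M(b)^2$. Thus
\begin{equation}\label{eq-KT}
b^3\le\tfrac12M(b)^2 .
\end{equation}

The next formula is a version of the divisor relations on spaces of genus zero maps (compare \cite{dJS}).

\begin{prop}\label{prop-formula}
There are real numbers $e_D\ge0$, indexed by the vertical prime divisors of $X$ and almost all zero, such that
\[
4(K_\cF+b)=f^*M(b)+\sum e_DD .
\]
Suppose in addition that all $m_D=1$. If the fiber of $g$ over a general point of some curve has two distinct components, which sweep out divisors $D$ and $D'$ of $X$ $($possibly equal$)$, then $\sqrt{e_D}+\sqrt{e_{D'}}\ge2$.
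\end{prop}

\begin{proof}
We may work on an open set $X^\circ$ with complement of codimension at least two, because restriction is injective on $H^2$. Choose $X^\circ$ so that $f$ is holomorphic on it, of the local form $(t,u,v)\mapsto(t^m,u)$, and so that $g$ is flat over its image.

Let $W^\circ$ be a resolution of the normalization of $X^\circ\times_SW$ which is an isomorphism over the smooth locus. Denote the projections by $p\colon W^\circ\to X^\circ$ and $q\colon W^\circ\to X$. The diagonal gives a section $x$ of $p$. The local form of $f$ shows that $p$ is smooth along $x$, and that the normal bundle of $x$ is $-K_\cF$. Shrinking $X^\circ$, we may assume that $p$ is flat.

The class $c=q^*b-2x$ has degree zero on the fibers of $p$. Over the open set where $p$ is a $\PP^1$-bundle, it equals the pull-back of $c|_x$. Hence
\[
c=p^*(c|_x)+V
\]
for a vertical real divisor $V$. It follows that $p_*(c^2)=p_*(V^2)=-\sum e_DD$. Here $-e_D$ is the self-intersection of $V$ on the surface lying over a small disc transverse to $D$. Zariski's lemma gives $e_D\ge0$. On the other hand, expanding $c^2$ gives
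\[
p_*(c^2)=f^*M(b)-4b-4K_\cF .
\]
This proves the formula.

For the second statement, let $\Sigma\subset W$ be the inverse image of a small disc transverse to the curve. Choose sections $x,x'$ of $\Sigma$ through general points of the two components. Since $f$ is a submersion there, the surfaces that compute $e_D$ and $e_{D'}$ are both $\Sigma$. So $e_D=-V^2$ and $e_{D'}=-V'^2$, where $V$ and $V'$ are vertical divisors on $\Sigma$ having the same intersection numbers with fiber components as $b-2x$ and $b-2x'$.

The divisor $x'-x$ is linearly equivalent to an integral vertical divisor $U$, which is not a multiple of the fiber. Hence $U^2\le-1$. Modulo the fiber, $V-V'=2U$. The triangle inequality gives the claim.
\end{proof}

\subsection{The Minimal Model Program over a curve}

\begin{setup}\label{setup}
Let $X$ be a compact K\"ahler three-fold with $\dim R(X)=1$, such that $-K_X$ is $\e$-nef. Then $H^{2,0}(X)=0$, so $X$ is projective. After doubling $\e$, we may assume that $\alpha$ is rational. Put $\beta=\alpha-K_X$.

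The MRC fibration is a morphism $f\colon X\to E$ onto a curve of positive genus, and its general fiber $F$ is a rational surface. By Theorem \ref{thm-pos}, the class $K_{X/E}+\beta=\alpha-f^*K_E$ is pseudo-effective. So $E$ is an elliptic curve, by Lemma \ref{lem-small}.

Run the $K_X$-MMP with scaling of $\beta$ \cite{BCHM}. It gives a birational contraction $\phi\colon X\dashrightarrow X'$ and a Mori fiber space $h\colon X'\to Z$, both over $E$. Let $t\in(0,1)\cap\QQ$ be the pseudo-effective threshold. Choose $\Theta=\frac1mG\sim_\QQ t\beta$, where $G$ is a smooth very ample divisor and $m\ge8$. Write $\Theta'=\phi_*\Theta$. Every step is $(K_X+\Theta)$-non-positive, and
\begin{equation}\label{eq-mmp}
K_{X'}+\Theta'\sim_\QQ h^*\eta,\qquad
\alpha\ge K_X+\Theta=\phi^*h^*\eta+N .
\end{equation}
Here $\eta$ is nef, and $N$ is effective and $\phi$-exceptional. By Lemma \ref{lem-small}, the coefficients of $N$ are at most $\e$. The same holds for every effective real divisor on $Z$ which is $\le\eta$.

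Either $Z=E$, or $Z$ is a surface whose general fiber $\Phi$ over $E$ is $\PP^1$. In the second case, let $R$ be a general fiber of $h$ and put $e=\eta\cdot\Phi$. In the first case, put $e=0$ and $R=0$.

The singular points and the flipping curves lie over finitely many points of $E$. So $\phi$ induces on general fibers a morphism $F\to F'$, which is a composition of $r$ smooth blow-downs. Let $E_1,\dots,E_r$ be the total transforms on $F$ of the contracted curves. Then
\begin{equation}\label{eq-fiber}
\Theta|_F\equiv-K_F+eR+\sum_{i=1}^rn_iE_i,\qquad N|_F=\sum_{i=1}^r n_iE_i,\qquad 0\le n_i\le\e .
\end{equation}
\end{setup}

\begin{prop}\label{prop-base}
If $Z$ is a surface, it is a $\PP^1$-bundle over $E$ and $-K_Z$ is nef. In both cases $e\le4\e$, and, with $A=-h^*K_Z$,
\[
K_{X'}+\Theta'\equiv aA+\lambda F',\qquad a=e/2,\qquad 0\le\lambda\le\e .
\]
\end{prop}

\begin{proof}
If $Z=E$, this follows from \eqref{eq-mmp}. Suppose that $Z$ is a surface. It has Du Val singularities \cite[Theorem 1.2.7]{MP08}. The canonical bundle formula \cite{Amb04} gives
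\[
\eta\sim_\QQ K_Z+B_Z+M_Z ,
\]
where the discriminant $B_Z$ is effective and $M_Z$ is nef.

\emph{Step 1: the coefficients of $B_Z$ along curves dominating $E$ are at most $2/3$.}
(Compare \cite{HJL}.) A $(-1)$-curve $\Gamma$ in a fiber of $F\to\Phi$ has $\Theta\cdot\Gamma=1+N\cdot\Gamma\ge1-\e$. Since $\Theta\cdot R=2$, its multiplicity in the fiber is at most $2$. In a reducible fiber the largest multiplicity is attained on a $(-1)$-curve, so all multiplicities are at most $2$. Thus, for any fiber $R_0$, the pairs $(F,\frac12R_0)$ and $(F,G|_F)$ are log canonical. By convexity, so is $(F,\Theta|_F+\frac13R_0)$. Since $N$ is effective, this proves the bound.

\emph{Step 2: a boundary of relative degree two.}
Let $B$ be the positive multiple of $B_Z^{\rm hor}+M_Z$ with $B\cdot\Phi=2$, where $B_Z^{\rm hor}$ is the part dominating $E$. The factor is $2/(2+e)\le1$, so $K_Z+B\le\eta$. Theorem \ref{thm-pos}, applied after a small ample perturbation, shows that $K_Z+B$ is pseudo-effective. It has degree zero on $\Phi$, so
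\[
K_Z+B\equiv\lambda_0\Phi+N_0 .
\]
Here $\lambda_0\ge0$, and $N_0$ is an effective vertical divisor whose support contains no whole fiber. The number $\lambda_0$ and the coefficients of $N_0$ are at most $\e$.

Every horizontal curve $\Gamma$ satisfies
\begin{equation}\label{eq-hor}
(K_Z+\tfrac32B)\cdot\Gamma\ge0 .
\end{equation}
Indeed, if $\Gamma^2\ge0$, then both $K_Z+B$ and $B$ are non-negative on $\Gamma$. If $\Gamma^2<0$, Step 1 bounds the left side below by $(K_Z+\Gamma)\cdot\Gamma$. This is non-negative because $\Gamma$ dominates $E$.

Summing \eqref{eq-hor} over the components of $B_Z^{\rm hor}$, and using that $M_Z$ is nef, we obtain
\[
B^2\ge-2(K_Z+B)\cdot B=-4\lambda_0-2N_0\cdot B .
\]

\emph{Step 3: $Z$ is a $\PP^1$-bundle.}
The minimal resolution of $Z$ is obtained from a $\PP^1$-bundle by $s$ blow-ups, where $K_Z^2=-s$. There are at most $s$ reducible fibers, with at most $2s$ components in total. The divisor $K_Z$ has degree at least $-1$ on each of these components, and $B$ has non-negative degree on them. Hence $N_0\cdot B\le2\e s$ and $K_Z\cdot N_0\ge-2\e s$. Using $N_0^2=N_0\cdot(K_Z+B)$, we find
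\[
-s=K_Z^2=B^2-4\lambda_0-N_0\cdot B+K_Z\cdot N_0\ge-8\e(1+s).
\]
Thus $s=0$.

\emph{Step 4: conclusion.}
For a section $\sigma$ of $Z\to E$, inequality \eqref{eq-hor} now reads $\sigma^2\ge-3\lambda_0$. So $\sigma^2\ge0$. Hence $-K_Z$ is nef, and together with $\Phi$ it spans both the nef cone and the pseudo-effective cone. In particular $\eta\equiv-\frac e2K_Z+\lambda\Phi$ with $\lambda\ge0$. On such an elliptic ruled surface, $-2K_Z$ is numerically equivalent to an effective divisor. Therefore $e/4\le\e$ and $\lambda\le\e$.
\end{proof}

\begin{cor}\label{cor-fiber}
We have $r\le9$, and $-K_F$ is nef.
\end{cor}

\begin{proof}
We have $r\le9-K_F^2$. Squaring \eqref{eq-fiber} gives $0<K_F^2+16\e+2\e r$. Hence $K_F^2\ge0$ and $r\le9$. By Riemann--Roch, $|-K_F|\ne\emptyset$.

Suppose that $K_F\cdot\Gamma>0$ for a curve $\Gamma$. Then $\Gamma$ is a component of an anti-canonical divisor, so $R\cdot\Gamma\le2$. We claim that $E_i\cdot\Gamma\le27$ for all $i$. This is clear if $\Gamma$ is contracted in $F'$. Otherwise it suffices to bound the multiplicities of the image of $\Gamma$. They are at most $2$ if $F'$ is a conic bundle. They are at most $27$ if $F'$ is a del Pezzo surface, since $-3K_{F'}$ is very ample.

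Now \eqref{eq-fiber} gives $0<\Theta\cdot\Gamma\le-1+C\e$, a contradiction.
\end{proof}

\section{Proof of the Main Results}\label{sec4}

In the first three subsections we prove Theorem \ref{thm-coh}. Thus $X$ is a compact K\"ahler three-fold and $-K_X$ is $\e$-nef, with associated classes $\alpha$ and $\beta=\alpha-K_X$.

\subsection{The case of $X$ being non-uniruled}

There is a universal integer $m_0$ such that $|m_0K_V|\ne\emptyset$ for every non-uniruled smooth projective three-fold $V$. This follows from the non-vanishing theorem in dimension three and \cite[Corollary 0.4]{VZ09}.

By \cite{Lin}, the manifold $X$ has arbitrarily small projective deformations. They are non-uniruled \cite{Fuj81,Lev81}. By semi-continuity, there is a divisor $D\in|m_0K_X|$. Since $\alpha\ge K_X=D/m_0$, Lemma \ref{lem-small} gives $D=0$. Hence $c_1(X)=0$.

\subsection{The case of $R(X)$ being a surface}

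We use the notation of Subsection \ref{sub-formula} for the MRC fibration. Since $\beta\cdot R>2$, the K\"ahler class $b=2\beta/(\beta\cdot R)$ satisfies $K_X+b\le\alpha$. Proposition \ref{prop-formula} gives
\begin{equation}\label{eq-star}
\alpha\ge K_X+b=(K_X-K_\cF)+\tfrac14f^*M(b)+\tfrac14\sum e_DD .
\end{equation}

The surface $S$ is non-uniruled, so $12K_S$ has a non-zero section. By \eqref{eq-KF}, its pull-back is a section $\sigma$ of $12(K_X-K_\cF)$. Thus all the terms on the right of \eqref{eq-star} are pseudo-effective. Lemma \ref{lem-small} and Proposition \ref{prop-formula} now give the following.
\begin{itemize}
\item[(i)] The section $\sigma$ has no zeros. In particular, all $m_D=1$.
\item[(ii)] All $e_D\le4\e$. So the fiber of $g$ over a general point of a curve has at most one component that sweeps out a divisor of $X$.
\end{itemize}

There is an elementary $K_X$-negative contraction $\psi\colon X\to X_1$ such that $K_X+b$ is non-positive on the contracted curves. If $K_X+b$ is not nef, this is the cone and contraction theorem of \cite[Section 3]{HP15}. If it is nef, it is trivial on the fibers of a holomorphic fibration onto a surface \cite[Theorem 1.4]{HP15}, and we take an extremal contraction over that surface.

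By Mori's classification \cite{Mor82,Pet98}, the map $\psi$ is the blow-up of a smooth curve, or contracts a divisor to a point, or is a conic bundle over a smooth surface.

\begin{claim}
The map $\psi$ is not the blow-up of a curve.
\end{claim}

\begin{proof}
Suppose that it is, with center $\Gamma$ and exceptional divisor $D$. Near a general point of $\Gamma$, define the foliation on $X_1$ by a $2$-form $\tau$ without divisorial zeros. By (i), $\sigma$ is a unit times $\tau^{\otimes12}$, and $\psi^*\tau$ does not vanish along $D$.

In coordinates with $\Gamma=\{x=y=0\}$, the pull-back of $dx\wedge dy$ does vanish along $D$. So one of the other two coefficients of $\tau$ is non-zero at a general point of $\Gamma$. This means that the foliation is regular there and is not tangent to $\Gamma$. We may therefore choose the coordinates so that it is generated by $\partial/\partial x$.

Then $f=\iota(y,z)$ for a meromorphic map $\iota$. At a general point of $D$, both $f$ and $(y,z)$ are submersions. Hence $\iota$ is a local biholomorphism at a general point $(0,z)$. The fiber over $\iota(0,z)$ contains a ruling of $D$ and the strict transform of the line $\{(x,0,z)\}$. As $z$ varies, both sweep out divisors of $X$. This contradicts (ii).
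\end{proof}

\begin{claim}
The map $\psi$ does not contract a divisor to a point.
\end{claim}

\begin{proof}
Suppose that it contracts $D$ to a point. Write $K_X=\psi^*K_{X_1}+aD$, where $a\in\{\frac12,1,2\}$. Then $a^3D^3=a\,K_X^2\cdot D\ge\frac12$. By the choice of $\psi$, there is $c\in(0,a]$ such that $b_1=b+cD$ is numerically trivial on $D$. The class $b_1$ contains a K\"ahler current which is smooth off $D$, so it is nef and big \cite{Pau98}. The rational surface $D$ does not dominate $S$, so $b_1\cdot R=2$.

Since $-D|_D$ is ample, every positive current in $K_X+b$ contains $(a-c)[D]$. Hence $a-c\le\e$, and so $c\ge a/2$. This gives
\[
b_1^3=b^3+c^3D^3\ge\tfrac1{16}.
\]

For the same reason, every positive current in $K_X+b_1$ contains $a[D]$. Subtracting $c[D]$ leaves a positive current in $K_X+b$. So the original current has Lelong numbers at most $\e$ off $D$. Proposition \ref{prop-formula} gives $K_X+b_1\ge\frac14f^*M(b_1)$. Lemma \ref{lem-small}(2) and \eqref{eq-KT} now yield $b_1^3\le8\e^2$, a contradiction.
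\end{proof}

Thus $\psi$ is a conic bundle, and we may take it as our map $f\colon X\to S$. By (i) and (ii), its discriminant is empty and $12K_S\sim0$. So $f$ is a $\PP^1$-bundle.

Write $b=-K_X+f^*\eta$. Then $M(b)=4\eta$, so $\eta$ is K\"ahler. Also $f^*\eta\le\alpha$, so $\eta^2\le\e^2$. By \eqref{eq-KT},
\[
0<b^3=(-K_X)^3+6\eta^2\le8\eta^2 .
\]
Hence the integer $(-K_X)^3$ is zero. The rank three bundle $\cV=f_*\cO(-K_{X/S})$ is self-dual by the Killing form. It satisfies $c_1(\cV)\equiv0$ and $c_2(\cV)=\frac12K_X^3=0$.

\begin{claim}
The bundle $\cV$ is $\eta$-semistable.
\end{claim}

\begin{proof}
If not, self-duality gives a saturated line subsheaf $L\subset\cV$ with $L\cdot\eta>0$. It is isotropic, since $-2L$ has no sections. The filtration $L\subset L^\perp\subset\cV$ gives $0=c_2(\cV)\ge-L^2$.

Thus $L$ is a non-zero integral class in the closure of the positive cone. The canonical cover of $S$ is a K3 surface or a torus, and has degree $d\le6$. On it, $L$ is numerically equivalent to an effective divisor. Hence so is $dL$ on $S$.

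The inclusion $L\subset\cV$ defines a divisor $D\in|-K_{X/S}-f^*L|$. The class $f_*(b\cdot D)=2(\eta-L)$ is pseudo-effective. Therefore $\alpha\ge f^*L$, and Lemma \ref{lem-small} gives $1/d\le\e$, a contradiction.
\end{proof}

By the Bogomolov inequality and the Hodge index theorem, the Jordan--H\"older factors of $\cV$ are locally free with vanishing real Chern classes. They are Hermitian flat by the Uhlenbeck--Yau theorem. Hence $\cV$ is nef. Since $-K_{X/S}\equiv-K_X$ is a quotient of $f^*\cV$, it is nef too.

\subsection{The case of $R(X)$ being a curve}

We work in Setting \ref{setup}. On every model over $E$, we write $F$ for the numerical class of a fiber. Put
\[
L=-K_{X'}+A,\qquad H=8L,
\]
and let $\cV_p$ be the direct image of $\cO_{X'}(pH)$ on $E$.

By Corollary \ref{cor-fiber}, $-K_{F'}$ is nef. Since $A|_{F'}\equiv2R$ and $-K_{X'}$ is $h$-ample, $L|_{F'}$ is ample, with square at most $17$. By Reider's theorem, $4L|_{F'}$ is very ample. By Kodaira vanishing and Castelnuovo--Mumford regularity, the section ring of $H|_{F'}$ is generated in degree one. By Riemann--Roch, the rank of $\cV_p$ is at most $Cp^2$.

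\begin{claim}\label{claim-flat}
Every $\cV_p$ is numerically flat.
\end{claim}

\begin{proof}
Put $c=2^{-10}$. Let $\Gamma\equiv(c-(1+c)a)A+\e F$ be the pull-back of a general ample $\QQ$-divisor on $Z$ with small coefficients. Put $\Delta=(1+c)\Theta'+\Gamma$.

The pair $(F',\Delta|_{F'})$ is klt. Indeed, its crepant pull-back to $F$ has boundary
\[
(1+c)\Theta|_F+\Gamma|_F+c\sum(1-n_i)E_i-N|_F .
\]
Since $r\le9$, the third term has simple normal crossing support and coefficients less than $1/2$. The first two terms are small multiples of smooth curves.

By Proposition \ref{prop-base},
\[
K_{X'}+\Delta\equiv cL+\big((1+c)\lambda+\e\big)F .
\]
Theorem \ref{thm-pos}(1), with $k=8/c$, shows that the quotients of $\cV_1$ have slopes at least $-C\e$. Their ranks are bounded and their degrees are integers, so $\cV_1$ is nef. The map $\Sym^p\cV_1\to\cV_p$ is generically surjective, so every $\cV_p$ is nef.

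Suppose that some $\cV_p$ has positive degree. It then has an ample subbundle, whose symmetric powers give an effective $\QQ$-divisor $D\equiv L-\mu F$ with $\mu>0$. Since $\cV_1$ is nef, for arbitrarily small $\nu>0$ there is an effective $\QQ$-divisor $D_\nu\equiv L+\nu F$ whose restriction to $F'$ is a small multiple of a smooth curve.

Fix $\gamma>0$ so small that $\gamma D+(1-\gamma)D_\nu$ is klt on $F'$ for all small $\nu$. By Theorem \ref{thm-pos}, the class
\[
K_{X'}+\gamma D+(1-\gamma)D_\nu\equiv A+\big((1-\gamma)\nu-\gamma\mu\big)F
\]
is pseudo-effective. This is false for small $\nu$: either $A=0$, or $A$ comes from the boundary of the pseudo-effective cone of $Z$.
\end{proof}

By Lemma \ref{lem-flat}, $P_0=\operatorname{Proj}\bigoplus\cV_p$ is a locally constant fibration with fiber $F'$. It is the relative ample model of $L$, so $X'\dashrightarrow P_0$ is a birational contraction. This map is an isomorphism on general fibers, and all fibers of $X'\to E$ are irreducible. Hence it is an isomorphism in codimension one. The transforms of $H$ and of $A=L+K_{X'}$ on $P_0$ are therefore invariant.

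We now construct a sequence of blow-ups $P_j\to\dots\to P_0$, together with invariant line bundles $H_j$, starting from $H_0=\cO_{P_0}(1)$. They will have the following properties.
\begin{itemize}
\item $P_j\to E$ is locally constant, with fiber $F_j$.
\item $X\dashrightarrow P_j$ is a birational contraction, and $F\to F'$ factors through $F_j$.
\item On $F_j$, the bundle $H_j$ is very ample and $H_j-H_0$ is nef.
\item $10^jH_0-H_j$ is an effective exceptional divisor over $P_0$.
\end{itemize}

\begin{claim}\label{claim-blow}
If $X\dashrightarrow P_j$ contracts a divisor, then $P_{j+1}$ can be constructed, and $F_{j+1}\to F_j$ is not an isomorphism.
\end{claim}

\begin{proof}
Let $\Theta_j$ and $N_j$ be the transforms of $\Theta$ and $N$ on $P_j$. Let $A_j$ be the pull-back of the transform of $A$ on $P_0$. Then
\begin{equation}\label{eq-j}
K_{P_j}+\Theta_j\equiv aA_j+N_j+\lambda F .
\end{equation}
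The classes $A_j$ and $N_j$ are invariant. Put $\cJ=\cJ(P_j,3\Theta_j)$.

\emph{The ideal $\cJ$ is non-trivial.}
Let $D\subset X$ be a prime divisor contracted on $P_j$. Since $A$ is nef on $X'$, the negativity lemma shows that its pull-back from $X'$ is at most its pull-back from $P_0$, as divisors. Comparing \eqref{eq-mmp} with \eqref{eq-j}, we see that the discrepancy of $D$ with respect to $(P_j,\Theta_j)$ is at most the coefficient of $D$ in $N$. So it is at most $\e$. If $d\ge1$ is the discrepancy of $D$ over the manifold $P_j$, then
\[
3\operatorname{ord}_D\Theta_j\ge3(d-\e)\ge d+1 .
\]
Hence $\cJ\ne\cO_{P_j}$.

\emph{The ideal on a general fiber.}
The pair $(F,3\Theta|_F)$ is klt. So $\cJ|_{F_j}$ vanishes only at fundamental points of $F\to F_j$.

Write $\pi\colon F_j\to F'$. Summing over the curves contracted by $\pi$, we have on $F_j$
\[
2H_j-K_{F_j}-3\Theta_j\equiv\big(2H_j-\pi^*(-2K_{F'}+3aA)\big)+\sum(2-3n_i)E_i .
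\]
The term in parentheses is nef, and has degree at least $2$ on each $\pi$-exceptional curve. The sum has degree at least $-2$ on such a curve, and non-negative degree on every other curve. So the left side is nef. By Nadel vanishing and Castelnuovo--Mumford regularity, $\cJ\otimes\cO(5H_j)$ is globally generated on a general fiber.

\emph{The zero set is constant.}
Let $\cW$ be the direct image of $\cJ\otimes\cO(5H_j)$ on $E$. It is a subsheaf of $\cV_p$ with $p=5\cdot10^j$. Since $j\le r\le9$, its rank is bounded.

By \eqref{eq-j}, the class $5H_j-K_{P_j}-3\Theta_j+3\lambda F$ is numerically invariant, and it is ample on the fibers. By Lemma \ref{lem-flat}(2), it becomes ample after adding $\e F$. Theorem \ref{thm-pos}(2) then shows that the quotients of $\cW$ have slopes at least $-4\e$. Therefore $\cW$ is nef.

By Lemma \ref{lem-flat}(1), $\cW$ is a constant linear system over the universal cover of $E$. Let $\Sigma\subset P_j$ be its reduced base locus, as a system of sections of $5H_j$. It contains the zero set of $\cJ$, so it is non-empty. It meets a general fiber in at most nine points, all of which are fundamental for $F\to F_j$. Thus $\Sigma$ is a disjoint union of constant multi-sections.

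Let $P_{j+1}$ be the blow-up of $\Sigma$, and let $H_{j+1}$ be $10H_j$ minus the exceptional divisor. All the required properties hold.
\end{proof}

Since $r\le9$, the construction stops. We then have a map $X\dashrightarrow P_j$ which is an isomorphism in codimension one and on general fibers. The transform of $\beta$ is ample on a general fiber of $P_j$, hence on every fiber by local triviality. So $X$ and $P_j$ are relative ample models of the same divisor, and $X\cong P_j$.

Finally, $-K_X$ is invariant, and it is nef on the fiber by Corollary \ref{cor-fiber}. By Lemma \ref{lem-flat}(2), it is nef. This completes the proof of Theorem \ref{thm-coh}. \qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
For three-folds, combine Corollary \ref{cor-lelong} with Theorem \ref{thm-coh}. If $\dim X\le2$, take the product with a flat torus of dimension $3-\dim X$ and diameter at most $\diam X$. The product is not rationally connected, and it satisfies \eqref{eq-main} with $2\e$ in place of $\e$.
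\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} and Corollary \ref{cor}]
If $X$ is rationally connected, take $Y$ to be a point. Otherwise $-K_X$ is nef by Theorem \ref{thm-gap}, and the structure theorem \cite{CH19,MW,MWWZ} gives the fibration $X\to Y$.

The fiber is simply connected. So $\pi_1(X)=\pi_1(Y)$, which is virtually abelian by the Beauville--Bogomolov decomposition. The manifolds $X$ and $Y$ have the same Albanese torus. Its constant vector fields lift to parallel vector fields on $Y$, and then to $X$ by local constancy. Their flows trivialize the Albanese map locally. The list in the non-projective case is \cite[Theorem 1.3]{MW}.
\end{proof}

\end{document}
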